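\documentclass[11pt,letterpaper,oneside,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,mathrsfs,hyperref}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Li}{Li}
\newcommand{\Lo}{\mathscr{L}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Primes with a given Frobenius trace]{Primes with a given Frobenius trace\\ for all irreducible Artin representations}
\author{Claude}
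\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\rho$ be an irreducible Artin representation of dimension $d$ over any number field, and let $\Lo$ be the logarithm of its analytic conductor. Under the extended Riemann hypothesis, whose proof has recently been announced, we show that every value of $\operatorname{tr}\rho$ of density $\delta$ is the Frobenius trace of a prime of norm at most $\exp(c\,\delta^{-3}\log^4 2d)\Lo^2$. We also show that the traces are equidistributed once $\log x/\log^4(2\Lo)\to\infty$. Earlier forms of the Chebotarev density theorem lose a factor exponential in a power of $d$ in these problems, even with Artin's conjecture. The same results hold for the number of degree-one primes above $p$ in an arbitrary number field. For reducible representations, we show that equidistribution can fail up to $\exp(d^{1/4}/10)$.
\end{abstract}

\maketitle

\section{Introduction}

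Consider a Galois extension $L/K$ of number fields with group $G$, and write $\sigma_\p$ for the Frobenius class of an unramified prime $\p$ of $K$. Lagarias, Montgomery, and Odlyzko \cite{LMO} proved that, for $L\ne\Q$, each conjugacy class equals $\sigma_\p$ for some $\p$ with $\N\p\le d_L^B$, where $d_L$ is the absolute discriminant. Kadiri and Wong \cite{KW} obtained $B=310$ for all such fields. The extended Riemann hypothesis (ERH) for $\zeta_L(s)$ gives $\N\p\ll(\log d_L)^2$ \cite{LO}, and Fiori \cite{Fi} showed that the exponent $2$ cannot be lowered.

In 2026, the zero-free half-plane of \cite{OAI} was extended to all Dedekind zeta functions by Cureton and Thorner, who reached $\Re s>31/32$, and by Liu (see \cite{Liu}). Frei, Sofos, and Widmer \cite{FSW} worked out the resulting Chebotarev theorem. Following announcements by Alp\"oge, proofs of ERH and of Artin's holomorphy conjecture have now appeared as preprints \cite{ERH1,ERH2}.

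These advances leave open the dependence on the group. One is usually handed a non-Galois field of degree $d$, or a Galois representation of dimension $d$, rather than $L$ itself. Since $\log d_L\gg|G|$, and $|G|$ may be $d!$ or more, the bound $(\log d_L)^2$ can be enormous in terms of the given data.

Artin's conjecture helps only in part. Let $D\subseteq G$ be a conjugation-invariant set of density $\delta$. Refining work of Murty, Murty, and Saradha \cite{MMS}, Bella\"iche \cite{Be} bounded the least prime with $\sigma_\p\subseteq D$, under ERH and Artin's conjecture, by $\varphi_G(D)^2$ times a logarithmic factor. Here
\begin{equation}\label{phi}
\varphi_G(D)=\inf_f\frac{\lambda(f)}{\langle f,1\rangle},\qquad \lambda(f)=\sum_{\xi\ \mathrm{irreducible}}|\langle f,\xi\rangle|\,\xi(1),
\end{equation}
and $f$ runs over the real class functions of positive mean with $f\le0$ outside $D$. He found $\varphi_G(D)$ to be polynomial in $d$ for certain sets, such as the fixed-point-free elements of a transitive group. The general estimate, however, is $\varphi_G(D)\le\sqrt{|G|/\delta}$. For the elements with exactly $k$ fixed points, inclusion--exclusion gives $3^d/\delta$, and approximate inclusion--exclusion \cite{LN} still needs about $\sqrt d$ moments. For full cycle types, see Cho, Lemke Oliver, and Zaman \cite{CLZ}.

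We show that a quasi-polynomial dependence on $d$ suffices for every finite group. Call a character $\chi$ of $G$ \emph{admissible} if it is induced from an irreducible character of a subgroup. All irreducible characters and all transitive permutation characters are admissible. Replacing $L$ by the fixed field of $\ker\chi$, we may suppose that $\chi$ is faithful. With $\mathfrak f(\chi)$ the Artin conductor and $n_K=[K:\Q]$, put
\[
d=\chi(1),\qquad \Lo=\log\big(d_K^{\,d}\,\N\mathfrak f(\chi)\big)+d\,n_K .
\]

\begin{theorem}\label{main}
Let $L/K$ be a Galois extension of number fields with group $G$, and assume ERH for $\zeta_L(s)$. Let $\chi$ be a faithful admissible character which takes the value $t$ on a proportion $\delta>0$ of $G$. Then some unramified degree-one prime $\p$ of $K$ satisfies $\chi(\sigma_\p)=t$ and
\[
\N\p\le\exp\big(c\,\delta^{-3}\log^4 2d\big)\,\Lo^2,
\]
where $c$ is an absolute constant.
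\end{theorem}

For permutation characters the dependence on $\delta$ is better.

\begin{theorem}\label{fields}
Let $E$ be a number field of degree $n\ge2$, and assume ERH for its Galois closure. Let $r_E(p)$ be the number of degree-one primes of $E$ above $p$, and let $S\subseteq\Z$. If the primes with $r_E(p)\in S$ have density $\delta>0$, then one of them is unramified in $E$ and satisfies
\[
p\le\exp\big(c\,\delta^{-2}\log^4n\big)(\log d_E)^2 .
\]
\end{theorem}

We keep ERH as a stated hypothesis because \cite{ERH1,ERH2} are very recent. Artin's conjecture is never used. If $\zeta_L(s)$ is only known to have no zeros in $\Re s>\Theta$, where $\frac12\le\Theta<1$, our proofs give Theorems \ref{main} and \ref{fields} with the bounds raised to the power $1/(2-2\Theta)$. So the half-plane of Cureton and Thorner already yields both theorems with the sixteenth power of the stated bounds.

In Section \ref{equi} we prove an effective Sato--Tate law which is uniform over all admissible characters of all Galois groups.

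\begin{theorem}\label{ST}
Let $L/K$ and $\chi$ be as in Theorem \ref{main}, and let $\Phi:\C\to[0,1]$ be $1$-Lipschitz. For $x\ge(2\Lo)^3$,
\[
\sum_{\N\p\le x}\Phi(\chi(\sigma_\p))=\frac{\Li(x)}{|G|}\sum_{g\in G}\Phi(\chi(g))+O\Big(\frac{x\log^2 2d}{(\log x)^{3/2}}\Big),
\]
where $\p$ runs over the unramified degree-one primes of $K$.
\end{theorem}

As $d\le\Lo$, the error is $o(\Li(x))$ once $\log x/\log^4(2\Lo)\to\infty$. This is false, by an exponential margin, for general reducible characters.

\begin{theorem}\label{reducible}
For infinitely many $d$ there are a faithful character $\chi$ of degree $d$ of an abelian Galois group over $\Q$, with $\Lo\le d\log d$, and a $1$-Lipschitz $\Phi:\C\to[0,1]$, with the following property. The mean of $\Phi\circ\chi$ is at least $9/10$, but $\Phi(\chi(\sigma_p))=0$ for every unramified prime $p\le\exp(d^{1/4}/10)$.
\end{theorem}

Our results have limits. They do not improve on \cite{LO} for a single conjugacy class in general, and we do not know whether $\log^4 2d$ can be replaced by $\log 2d$, except when $G$ is solvable. The proofs use the classification of finite simple groups, through \cite{LS} and \cite{Ma}. On the other hand, Proposition \ref{barrier} shows that a power of $1/\delta$ in the exponent is unavoidable for any argument based on \eqref{phi}.

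To prove Theorem \ref{main}, we write $\chi$ as induced from a primitive character along a maximal chain of subgroups, so that $G$ acts on a tree of cosets. On average an element fixes one vertex at each level. At each fixed vertex, a short \emph{record} tells us which children are fixed, or else gives the value of the primitive character up to a root of unity (Section \ref{records}). Hence a quasi-polynomial number of cells covers most of $G$, and $\chi$ has a simple form on each. We then detect a cell by a lower-bound sieve weight built from Hecke characters (Section \ref{least}).

\subsection*{Notation}
All implied constants, as well as $c,c_1,c_2,\dots$, are absolute and positive. We write $\E$ and $\PP$ for mean and proportion over a finite group or coset, which is $G$ unless another is indicated. We set $\ell=\log 2d$, and we let $\mathcal P$ be the set of degree-one primes of $K$ that are unramified in $L$.

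\section{Records in primitive groups}\label{records}

\subsection{Frames and records}
Fix a sufficiently large constant $c_1$. Let $P$ be a finite group and $n\ge2$. An \emph{$n$-frame} for $P$ consists of a normal subgroup $N$, an action of $P$ on a set $\Delta=\Delta_1\sqcup\dots\sqcup\Delta_s$ which permutes the parts, and integers $k_i\ge1$ which are constant on each orbit of parts. We allow $s=0$. With $m_i=|\Delta_i|$, we require that
\begin{enumerate}
\item[(F1)] each $m_i\ge5$, and $N$ induces on $\Delta$ exactly the group $\prod_i\Alt(\Delta_i)$;
\item[(F2)] $\log[P:N]\le c_1\log^2n$;
\item[(F3)] $\prod_i m_i^{k_i}\le n^3$.
\end{enumerate}
A cycle of $g\in P$ on $\Delta$, possibly of length one, is \emph{short} if it has at most $k_i$ points in $\Delta_i$ for every $i$. Let $\kappa(g)$ be the number of short cycles of $g$. The \emph{record} of $g$ is the pair $r(g)=(gN,\{\text{short cycles of }g\})$, and its \emph{length} is
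\[
|r(g)|=1+\log[P:N]+4\kappa(g)\log n .
\]

\begin{lemma}\label{frame}
For any $n$-frame, the following hold.
\begin{enumerate}
\item[(i)] At most $n^4$ different short cycles occur among the elements of a coset of $N$.
\item[(ii)] $\E_P\,e^{\kappa}\le n^5$.
\item[(iii)] $\E_P|r(g)|\ll\log^2n$, and $\sum_re^{-|r|}\le1$, where $r$ runs over all records.
\end{enumerate}
\end{lemma}

\begin{proof}
All elements of a coset $hN$ permute the parts in the same way. Let $O$ be an orbit of this permutation, and let $i\in O$. A short cycle lying over $O$ has length $j|O|$ with $j\le k_i$, so there are at most $2m_i^{k_i|O|}$ candidates. By (F3), the sum of these numbers over all $O$ is at most $2n^3$. This proves (i).

The short cycles of $g$ over $O$ correspond to the cycles of length at most $k_i$ of $g^{|O|}$ on $\Delta_i$. Let $g$ be uniform in $hN$. By (F1), this permutation is uniform on a coset of $\Alt(\Delta_i)$, independently for different $O$. If $Y$ counts the cycles of length at most $k$ of a uniform element of a symmetric group, then
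\[
\E\binom Yj\le\frac1{j!}\Big(1+\frac12+\dots+\frac1k\Big)^j\le\frac{k^j}{j!},
\qquad\text{so}\qquad
\E\,e^Y=\sum_j(e-1)^j\,\E\binom Yj\le e^{(e-1)k}.
\]
Passing to a coset of the alternating group at most doubles this. Since $2e^{e-1}<5^{5/3}$, we get $\E_{hN}\,e^\kappa\le\prod_im_i^{5k_i/3}\le n^5$, which gives (ii).

By Jensen's inequality $\E_P\,\kappa\le5\log n$, and with (F2) this bounds the mean length. Finally, (i) gives $\sum_re^{-|r|}\le e^{-1}(1+n^{-4})^{n^4}\le1$.
\end{proof}

A frame for a quotient of $P$ pulls back to a frame for $P$. In the two constructions below we may therefore assume faithfulness.

\subsection{Primitive permutation groups}

\begin{proposition}\label{perm}
If $P$ acts primitively on a set of size $n\ge2$, then $P$ has an $n$-frame such that the record of $g$ determines the set of fixed points of $g$.
\end{proposition}

\begin{proof}
If $\log|P|\le c_1\log^2n$, take $N=1$ and $s=0$. By Mar\'oti's form of Cameron's theorem \cite[Theorem 1.1]{Ma}, either $|P|<n^{1+\log_2n}$, or $P$ is one of four Mathieu groups, or
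\[
A_m^s\le P\le S_m\wr S_s,\qquad n=\binom mk^s,\qquad 1\le k\le m/2,
\]
with the product action on $s$-tuples of $k$-subsets. Only the last case remains. There $\log|P|\le sm\log m+s\log s$ and $s\le\log_2n$. If $m<5$, this gives $\log|P|\ll\log^2n$. The same holds if $m\ge5$ and $k>\sqrt m$, since then $\log n\gg s\sqrt m\log m$.

So let $m\ge5$ and $k\le\sqrt m$. Take $N=A_m^s$, the natural action on $s$ parts of size $m$, and $k_i=k$. Then $[P:N]\le2^ss!$ and $m^{ks}\le(m/k)^{2ks}\le n^2$, so this is a frame. A point of the primitive action is a subset of $\Delta$ meeting each part in $k$ elements. It is fixed by $g$ exactly when it is a union of cycles of $g$, and such cycles must be short.
\end{proof}

\subsection{Primitive linear groups}
Write $\chi^\mu$ for the irreducible character of $S_m$ attached to a partition $\mu$.

\begin{lemma}\label{simple}
There is a constant $c_2$ with the following property. Let $S$ be a quasisimple group with a faithful irreducible character $\theta$ of degree $b$, and suppose that $\log|\Aut(S/Z(S))|>c_2\log^2b$. Then $S\cong A_m$ with $m\ge7$, and $\theta$ is the restriction of $\chi^\mu$, where $\mu_1=m-k$, $1\le k<m/3$, and $m^k\le b^3$.
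\end{lemma}

\begin{proof}
As $b\ge2$, we can exclude any finite list of simple groups by enlarging $c_2$. If $S/Z(S)$ is of Lie type, of rank $r$ over a field of $q$ elements, then $\log b\gg r\log q$ by the Landazuri--Seitz bounds \cite{LS}, while $\log|\Aut(S/Z(S))|\ll r^2\log q$. So these groups are excluded too. We are left with $S/Z(S)=A_m$, where $m$ is large and
\begin{equation}\label{smallb}
\log b<\sqrt{m\log m}.
\end{equation}
In the double cover of $A_m$, the preimage of a product of $\lfloor m/4\rfloor$ Klein four-groups with disjoint supports is a central product of quaternion groups. A faithful representation of the cover thus has degree at least $2^{\lfloor m/4\rfloor}$. Hence $S=A_m$.

Now $\theta$ is a constituent of some $\chi^\mu$ with $\mu_1\ge\mu_1'$, and $\chi^\mu(1)\le2b$. If $\mu_1\le m/6$, every hook has length at most $m/3$, so $\chi^\mu(1)\ge(3/e)^m$. This contradicts \eqref{smallb}, so $\mu_1>m/6$. Put $k=m-\mu_1\ge1$. We have
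\[
\chi^\mu(1)\ge\binom{\mu_1}j\qquad\text{for } j\le\min(\mu_1,k).
\]
Indeed, take a subdiagram made of the first row and $j$ further boxes, and place $1,\dots,j$ at the start of the first row. Any $j$ of the next $\mu_1$ integers can then fill the lower boxes, and each such standard tableau extends to $\mu$.

If $k\ge j=\lfloor m^{2/3}/2\rfloor$, we get $2b\ge2^j$, again contradicting \eqref{smallb}. Therefore $k<m^{2/3}/2$. Then $\mu\ne\mu'$, so $\chi^\mu$ restricts irreducibly, and $b\ge\binom{m-k}k\ge m^{k/3}$.
\end{proof}

\begin{proposition}\label{linear}
Let $\phi$ be a primitive irreducible character of $P$, and let $n=2\phi(1)$. There are an $n$-frame for $P$ and a $P$-invariant linear character $\omega$ of $N$ such that
\[
\phi(g)=\phi(h)\,\omega(h^{-1}g)\qquad\text{whenever } r(g)=r(h).
\]
\end{proposition}

\begin{proof}
Assume $\phi$ is faithful. By Clifford's theorem, its restriction to any normal subgroup is a multiple of one irreducible character. In particular, every abelian normal subgroup lies in the cyclic group $Z=Z(P)$.

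Let $F$ be the Fitting subgroup and $S_1,\dots,S_a$ the components of $P$. The generalized Fitting subgroup $F^*=FS_1\cdots S_a$ is a central product. The irreducible constituent of $\phi$ on it is a tensor product of faithful irreducible characters $\theta_0,\theta_1,\dots,\theta_a$ of the factors. Their degrees satisfy $b_0b_1\cdots b_a\le\phi(1)$, with $b_i\ge2$ for $i\ge1$.

If $F$ had nilpotency class $j\ge3$, the term $\gamma_{j-1}(F)$ of its lower central series would be abelian, normal, and not central. So $F$ has class at most $2$, its centre is $Z$, and $[F:Z]=b_0^2$. The group $F/Z$ has at most $b_0^{4\log_2b_0}$ automorphisms. At most $|\mathrm{Hom}(F/Z,Z)|\le b_0^2$ automorphisms of $F$ are trivial on both $Z$ and $F/Z$. Also $C_P(F^*)=Z(F^*)=Z$, and an automorphism of a perfect group is determined by its action modulo the centre. Therefore
\begin{equation}\label{order}
[P:Z]\le b_0^{\,2+4\log_2b_0}\;a!\,\prod_{i=1}^a|\Aut(S_i/Z(S_i))| .
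\end{equation}

Number the components so that $(S_i,\theta_i)$ satisfies the hypothesis of Lemma \ref{simple} exactly for $1\le i\le s$. For these $i$, the lemma supplies $m_i$, $k_i$, and a unique partition $\mu(i)$. The direct product $U=S_1\times\dots\times S_s$ is normal in $P$, and $\theta=\theta_1\otimes\dots\otimes\theta_s$ is $P$-invariant. Let $N=Z\times U$, and let $\Delta_i$ be the set of the $m_i$ subgroups of index $m_i$ in $S_i$, with $P$ acting by conjugation. Then (F1) and (F3) hold. After dividing \eqref{order} by $|U|$, each $i\le s$ contributes a factor $2$ and each $i>s$ contributes at most $\exp(c_2\log^2b_i)$. Since $a\le\log_2n$ and $\sum_i\log^2b_i\le\log^2n$, we obtain (F2).

The action on $\Delta$ maps $P$ into a product of wreath products of symmetric groups. Their tensor power representations \cite[\S4.3]{JK} extend $\theta$ to the character
\[
\hat\theta(g)=\prod_O\chi^{\mu(i_O)}\big(g^{|O|}|_{\Delta_{i_O}}\big)
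\]
of $P$, where $O$ runs over the orbits of $g$ on the parts and $i_O\in O$. When $\mu_1=m-k$, the value of $\chi^\mu$ depends only on the numbers of cycles of lengths $1,\dots,k$ \cite[I.7, Example 14]{Mac}. So $\hat\theta(g)$ depends only on $r(g)$.

By Gallagher's theorem \cite[Corollary 6.17]{Is}, $\phi=\hat\theta\xi$ for an irreducible character $\xi$ of $P/U$. The central subgroup $N/U$ acts in $\xi$ through a linear character $\omega$. Then $\xi(g)=\xi(h)\omega(h^{-1}g)$ for $g\in hN$, and the proposition follows.
\end{proof}

\section{The least prime with a given trace - Proofs of Theorems \ref{main} and \ref{fields}}\label{least}

\subsection{Weighted sums over primes}
For $f:G\to\C$, let $\|f\|$ be the least value of $\sum|a_i|$ over all expressions $f=\sum a_i\psi_i$ in which each $\psi_i$ is a linear character of a subgroup, extended by zero to $G$. Such expressions exist, by Fourier inversion on cyclic subgroups. A product of two functions $\psi_i$ is another of the same kind. Thus $\|\cdot\|$ is a norm with
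\[
\|f_1f_2\|\le\|f_1\|\,\|f_2\|,\qquad\|\bar f\|=\|f\|.
\]

\begin{lemma}\label{coset}
Suppose that $h\in G$ normalizes a subgroup $N$ and fixes a linear character $\omega$ of $N$. The function equal to $\omega(h^{-1}g)$ on $hN$, and to $0$ elsewhere, has norm at most $1$.
\end{lemma}

\begin{proof}
The quotient $\langle h,N\rangle/N$ is cyclic, so $\omega$ extends to $\langle h,N\rangle$. Our function is the average of $\overline{\psi(h)}\psi$ over all extensions $\psi$.
\end{proof}

Let $f^\natural(g)$ be the average of $f$ over the conjugacy class of $g$. Fix a smooth $w\ge0$, supported in $[\frac12,1]$, with $\int w=1$.

\begin{proposition}\label{analytic}
Let $\chi$ be faithful, $f:G\to\C$, and $x\ge2$.
\begin{enumerate}
\item[(i)] If $\zeta_L(s)$ has no zeros in $\Re s>\Theta$, where $\frac12\le\Theta<1$, then
\[
\sum_{\p\in\mathcal P}f^\natural(\sigma_\p)(\log\N\p)\,w(\N\p/x)=x\,\E f+O\big(\|f\|\,x^\Theta\Lo\big).
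\]
\item[(ii)] Under ERH for $\zeta_L(s)$,
\[
\sum_{\p\in\mathcal P,\ \N\p\le x}f^\natural(\sigma_\p)=\Li(x)\,\E f+O\big(\|f\|\,x^{1/2}\Lo\log x\big).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
By linearity we may take $f=\psi$, a linear character of a subgroup of index $m$. Then $f^\natural=\eta/m$ and $\E f=\langle\eta,1\rangle/m$, where $\eta=\Ind\psi$. The function $L(s,\eta)$ is a Hecke $L$-function of degree $mn_K$ over $\Q$. Its zeros are zeros of the zeta function of $L^{\ker\psi}$, and hence of $\zeta_L(s)$, by the Aramata--Brauer theorem.

Let $G_i$ be the ramification groups at a prime. The conductor exponent of a representation $V$ is $\sum_{i\ge0}[G_0:G_i]^{-1}\operatorname{codim}V^{G_i}$. When $G_i\ne1$, the codimension is at least $1$ for $\chi$ and at most $m$ for $\eta$. So $\mathfrak f(\eta)$ divides $\mathfrak f(\chi)^m$, and the logarithm of the analytic conductor of $L(s,\eta)$ is $O(m\Lo)$.

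Write $-\frac{L'}L(s,\eta)=\sum\Lambda_\eta(n)n^{-s}$. There are $O(m\Lo\log(|T|+2))$ non-trivial zeros with ordinate in $[T,T+1]$. The same quantity bounds $\frac{L'}L(-\frac12+iT,\eta)$, and the zero at $s=0$ has order at most $mn_K$ (see \cite[\S\S5--6]{LO}). Mellin inversion and a shift to $\Re s=-\frac12$ give
\[
\sum_n\Lambda_\eta(n)w(n/x)=\langle\eta,1\rangle x+O(m x^\Theta\Lo).
\]
Under ERH, \cite[Theorem 5.15]{IK} gives
\[
\sum_{n\le x}\Lambda_\eta(n)=\langle\eta,1\rangle x+O(mx^{1/2}\Lo\log^2x).
\]
In both sums, the terms with $n$ not prime contribute $O(mn_Kx^{1/2})$, and the ramified primes of degree one contribute $O(m\log\N\mathfrak f(\chi))$. Dividing by $m$ proves (i), and (ii) follows by partial summation.
\end{proof}

Suppose now that $f$ is real, that $\E f>0$, and that $f\le0$ outside a conjugation-invariant set $D$. Then $f^\natural\le0$ outside $D$ as well. By (i), some $\p\in\mathcal P$ has $\sigma_\p\subseteq D$ and
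\begin{equation}\label{detect}
\N\p\le\Big(c_3\,\frac{\|f\|}{\E f}\,\Lo\Big)^{1/(1-\Theta)}.
\end{equation}
It remains to construct $f$.

\subsection{The tree of fixed cosets}
Since $\chi$ is admissible, $\chi=\Ind_H^G\phi$ for a primitive irreducible character $\phi$ of some subgroup $H$. Choose a maximal chain $G=H_0>H_1>\dots>H_J=H$, where $J\ge0$. Put $n_j=[H_j:H_{j+1}]$ for $j<J$, and $n_J=2\phi(1)$. Then
\[
n_j\ge2,\qquad\prod_{j=0}^Jn_j=2d,\qquad J+1\le\frac\ell{\log2}.
\]
The cosets $yH_j$, ordered by inclusion, form a rooted tree with at most $2d$ vertices, on which $G$ acts. We say that $v=yH_j$ has level $j$, and we call it \emph{terminal} if $j=J$. Let $G_v$ be its stabilizer. Transitivity on each level gives
\begin{equation}\label{meanone}
\sum_{v\text{ of level }j}\PP(G_v)=1.
\end{equation}
A terminal vertex $v=yH$ carries the character $\phi_v(g)=\phi(y^{-1}gy)$ of $G_v$. The value $\chi(g)$ is the sum of $\phi_v(g)$ over the terminal vertices fixed by $g$.

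For each $v$ of level $j$ we choose an $n_j$-frame for $G_v$. If $j<J$, we apply Proposition \ref{perm} to the primitive action on the children of $v$. If $j=J$, we apply Proposition \ref{linear} to $\phi_v$. We write $N_v$, $\kappa_v$, $r_v$, $\omega_v$ for the associated objects.

The \emph{transcript} $\tau(g)$ is the subtree of vertices fixed by $g$, with each vertex $v$ labelled by $r_v(g)$. For a transcript $\tau$, let $|\tau|$ be the sum of the lengths of its records. Let $R(\tau)$ be its number of vertices and $k(\tau)$ its number of terminal vertices. Its \emph{cell} is $X_\tau=\{g:\tau(g)=\tau\}$.

\begin{lemma}\label{good}
For $0<\eps\le1$ there is a set $\mathcal T$ of at most $\exp(c_4\ell^2/\eps)$ transcripts whose cells cover a proportion at least $1-\eps$ of $G$, with $R(\tau)\le5\ell/\eps$ and $k(\tau)\le3/\eps$ for all $\tau\in\mathcal T$.
\end{lemma}

\begin{proof}
By \eqref{meanone} and Lemma \ref{frame}(iii),
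\[
\E\,k(\tau(g))=1,\qquad\E\,R(\tau(g))=J+1,\qquad\E\,|\tau(g)|\ll\sum_j\log^2n_j\le\ell^2.
\]
Let $\mathcal T$ consist of the transcripts for which none of these three quantities exceeds $3/\eps$ times its mean. By Markov's inequality, their cells cover a proportion at least $1-\eps$ of $G$.

The record at a vertex determines which of its children belong to the transcript. So Lemma \ref{frame}(iii), applied inductively from level $J$ to the root, gives $\sum_\tau e^{-|\tau|}\le1$. This bounds $|\mathcal T|$.
\end{proof}

Fix a transcript $\tau$. Let $V=V_\tau$ be the set of $g$ which, at every vertex $v$ of $\tau$, lie in the recorded coset of $N_v$ and have all the recorded cycles among their cycles. The elements of $G_v$ having a given cycle form a coset of the pointwise stabilizer of its support, and they normalize that stabilizer. Each condition defining $V$ is therefore covered by Lemma \ref{coset}, and $\|\one_V\|\le1$.

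For $g\in V$, let $W(g)$ be the total number of unrecorded short cycles of $g$ at the vertices of $\tau$. Put $W=0$ outside $V$. If $g\in V$ and $W(g)=0$, then $g$ has the prescribed record at each vertex of $\tau$, so it fixes no other vertex. Hence
\[
X_\tau=\{g\in V:W(g)=0\}.
\]
By Lemma \ref{frame}(i), $W$ is a sum of at most $(2d)^5$ functions of norm at most $1$. On $V$ we have $W/R(\tau)\le\max_{v\in\tau}\kappa_v$. Using Lemma \ref{frame}(ii) and \eqref{meanone}, we conclude that
\begin{equation}\label{Wbounds}
\|W\|\le(2d)^5,\qquad
\E\big(\one_Ve^{W/R(\tau)}\big)\le\sum_v\E\big(\one_{G_v}e^{\kappa_v}\big)\le\sum_jn_j^5\le(2d)^5.
\end{equation}

Finally, fix $h\in X_\tau$, and let $v_1,\dots,v_k$ be the terminal vertices of $\tau$. Put $a_i=\phi_{v_i}(h)$. Define $u_i(g)=\omega_{v_i}(h^{-1}g)$ on $V$, and $u_i=0$ elsewhere. The values of $u_i$ on $V$ are roots of unity. Proposition \ref{linear} and Lemma \ref{coset} give
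\begin{equation}\label{shape}
\chi=\sum_{i=1}^ka_iu_i\ \text{ on }X_\tau,\qquad\sum_{i=1}^k|a_i|\le d,\qquad\|u_i\|\le1.
\end{equation}

\subsection{Choosing a weight to detect a cell}
The short cycles at different vertices may be strongly correlated. We therefore need a sieve weight for the condition $W=0$ that uses nothing beyond \eqref{Wbounds}.

\begin{proposition}\label{weight}
For each transcript $\tau$ and each $A\ge\ell$, there is a real function $m_\tau$, supported on $V_\tau$, such that
\[
m_\tau\le\one_{X_\tau},\qquad\E(\one_{X_\tau}-m_\tau)\le e^{-A},\qquad\|m_\tau\|\le\exp\big(c_5R(\tau)A\ell\big).
\]
\end{proposition}

\begin{proof}
Put $R=R(\tau)$, $M=\lceil26RA\rceil$, and $q=e^{-1/(2R)}$. Define the polynomial
\[
Q(z)=\sum_{j=0}^M\binom Mj q^{M-j}(q-1)^j\binom{z-1}j .
\]
Then $Q(0)=1$. For an integer $z\ge1$, Cauchy's formula gives
\[
Q(z)=\frac1{2\pi i}\oint_{|u|=q^{-1/2}}u^{z-1}\Big(\frac{qu-1}{u-1}\Big)^M\frac{du}{u-1}.
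\]
On this circle $qu-1=(1-\bar u)/\bar u$, so the quotient in parentheses has modulus $q^{1/2}$. Hence
\[
|Q(z)|\le\frac{q^{(M-z)/2}}{q^{-1/2}-1}\le4R\,e^{(z-M)/(4R)} .
\]
Since $z\le Re^{z/(2R)}$, it follows that $(z-1)Q(z)^2\le16R^3e^{z/R-M/(2R)}$.

Now set $m_\tau=\one_V\,(1-W)\,Q(W)^2$. This function equals $1$ on $X_\tau$ and is at most $0$ elsewhere. By \eqref{Wbounds} and $R\le2d$,
\[
\E(\one_{X_\tau}-m_\tau)\le16R^3(2d)^5e^{-13A}\le e^{12\ell-13A}\le e^{-A}.
\]
The function $\one_V\binom{W-1}j=\one_V\prod_{i=1}^j(W/i-1)$ has norm at most $(\|W\|+1)^j$. The coefficients of the $\binom{z-1}j$ in $Q$ have absolute values summing to $1$. Thus $\|m_\tau\|\le(\|W\|+1)^{2M+1}\le e^{6\ell(2M+1)}$.
\end{proof}

\subsection{Permutation case}

\begin{proof}[Proof of Theorem \ref{fields}]
Let $L$ be the Galois closure of $E$, and let $\chi$ be the permutation character on the embeddings of $E$. Then $d=n$ and $\chi(\sigma_p)=r_E(p)$ for unramified $p$. Also $\Lo=\log d_E+n\ll\log d_E$ by Minkowski's bound. We may take $\phi=1$, so that $\chi$ is constant on each cell.

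Apply Lemma \ref{good} with $\eps=\delta/2$. There is a $\tau\in\mathcal T$ such that the value of $\chi$ on $X_\tau$ lies in $S$ and $\PP(X_\tau)\ge\delta/(2|\mathcal T|)$. So $\PP(X_\tau)\ge2e^{-A}$ for some $A$ with $\ell\le A\ll\ell^2/\delta$. The function $f=m_\tau$ of Proposition \ref{weight} satisfies $\E f\ge e^{-A}$ and $\|f\|\le\exp(O(\ell^4/\delta^2))$. We conclude by \eqref{detect}.
\end{proof}

\subsection{General case}
We use the following theorem of Evertse \cite{Ev}. For non-zero complex numbers $\alpha_1,\dots,\alpha_j$, the equation $\alpha_1\zeta_1+\dots+\alpha_j\zeta_j=1$ has at most $(j+1)^{3(j+1)^2}$ solutions in roots of unity for which no non-empty subsum vanishes.

\begin{proof}[Proof of Theorem \ref{main}]
Let $D=\{g:\chi(g)=t\}$. By Lemma \ref{good} with $\eps=\delta/2$, some $\tau\in\mathcal T$ has $\PP(X_\tau\cap D)\ge\delta/(2|\mathcal T|)$. In the notation of \eqref{shape}, put $a_0=-t$, $u_0=\one_V$, and $I=\{i:a_i\ne0\}$.

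Each $g\in X_\tau\cap D$ satisfies $\sum_{i\in I}a_iu_i(g)=0$. Partition $I$ into minimal non-empty subsets on which this sum vanishes. There are at most $(k+1)^{k+1}$ partitions. For a part $B$, Evertse's theorem leaves at most $|B|^{3|B|^2}$ possibilities for the family of ratios $u_i(g)/u_j(g)$ with $i,j\in B$.

Hence $X_\tau\cap D$ is covered by at most $(k+1)^{4(k+1)^2}$ sets $Y\subseteq V$ of the following kind. Each is defined by equations $u_i\bar u_j=\zeta$, with $\zeta$ a root of unity, and $\sum_{i=0}^ka_iu_i$ vanishes on it. In particular $X_\tau\cap Y\subseteq D$. The indicator function of one such equation is the average of the powers of $\bar\zeta u_i\bar u_j$ over a full period. Therefore $\|\one_Y\|\le1$.

Choose $Y$ with $\PP(X_\tau\cap Y)$ maximal. Since $k\le\min(6/\delta,d)$, we have $\PP(X_\tau\cap Y)\ge2e^{-A}$ for some $A$ with $\ell\le A\ll\ell^2/\delta^2$. Take $f=\one_Ym_\tau$, with $m_\tau$ from Proposition \ref{weight}. Then $f\le0$ outside $D$, and
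\[
\E f\ge e^{-A},\qquad\|f\|\le\exp\big(O(\ell^4/\delta^3)\big).
\]
The theorem follows from \eqref{detect} with $\Theta=\frac12$.
\end{proof}

\begin{remark}
Suppose that $G$ is solvable. The P\'alfy--Wolf bounds \cite[\S3]{MW} give $|P|\le n^{O(1)}$ in Proposition \ref{perm} and $[P:Z]\le n^{O(1)}$ in Proposition \ref{linear}. All frames may then be taken with $s=0$. Hence $|\mathcal T|\le\exp(O(\ell/\eps))$, and we may use $m_\tau=\one_{X_\tau}=\one_{V_\tau}$. The bound in Theorem \ref{main} becomes $(2d)^{c/\delta^2}\Lo^2$.
\end{remark}

\subsection{The key ideas and their sources}
\begin{enumerate}
\item[(i)] Detecting a set by a minorant of small norm is Bella\"iche's method \cite{Be}. Lemma \ref{coset} is a form of Deuring's reduction \cite{De}. Combinations of induced characters also replace Artin's conjecture in \cite{CLZ}.
\item[(ii)] The fixed vertices of a random tree automorphism, and the identity \eqref{meanone}, are familiar from arithmetic dynamics \cite{Jo}.
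\item[(iii)] The bound \eqref{order} follows the standard analysis of primitive linear groups used for Jordan's theorem, as in \cite{Co}.
\item[(iv)] The weight $(1-W)Q(W)^2$ has the shape of Selberg's lower-bound sieve, and $Q$ is a Meixner polynomial.
\end{enumerate}
The new step is the decomposition of an arbitrary admissible character into few cells, each with a minorant of small norm (Lemma \ref{good}, \eqref{shape}, and Proposition \ref{weight}).

\section{Equidistribution of Frobenius traces}\label{equi}

\begin{proof}[Proof of Theorem \ref{ST}]
Let $0<\eps\le1$, take $\mathcal T$ from Lemma \ref{good}, and put $M=\lceil2d^2/\eps^2\rceil$. For $\tau\in\mathcal T$, consider the function $\Phi(a_1z_1+\dots+a_kz_k)$ on the torus $|z_1|=\dots=|z_k|=1$. Let $\Phi_\tau$ be its convolution with the Fej\'er kernel of order $M$ in each variable. This is a trigonometric polynomial with values in $[0,1]$ and at most $(2M)^k$ coefficients, each of modulus at most $1$.

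The mean of $|z-1|^2$ against the kernel is $2/M$. So the convolution changes the function by at most $d\sqrt{2/M}\le\eps$. By \eqref{shape},
\[
|\Phi_\tau(u_1,\dots,u_k)-\Phi\circ\chi|\le\eps\quad\text{on }X_\tau .
\]
Apply Proposition \ref{weight} with $A=\ell+\log(|\mathcal T|/\eps)\ll\ell^2/\eps$, and set
\[
f=\sum_{\tau\in\mathcal T}m_\tau\,\Phi_\tau(u_1,\dots,u_k)-\eps .
\]
At $g\in G$, only the term $\tau=\tau(g)$ can be positive. Hence $f\le\Phi\circ\chi$, and so $f^\natural\le\Phi\circ\chi$. In the mean we lose at most $\eps$ from each of four sources: the omitted cells, the convolution, the replacement of $\one_{X_\tau}$ by $m_\tau$, and the constant term. Thus
\[
\E f\ge\E(\Phi\circ\chi)-4\eps,\qquad
\|f\|\le1+|\mathcal T|\,(2M)^{3/\eps}\exp(5c_5A\ell^2/\eps)\le\exp(c_6\ell^4/\eps^2).
\]

Choose $\eps=\sqrt{12c_6}\,\ell^2/\sqrt{\log x}$, and note that $x^{1/2}\Lo\le x^{5/6}$. If $\eps>1$, the theorem follows from Proposition \ref{analytic}(ii) for the constant function $1$. Otherwise $\|f\|\le x^{1/12}$, and the same proposition gives
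\[
\sum_{\p\in\mathcal P,\ \N\p\le x}\Phi(\chi(\sigma_\p))\ge\big(\E(\Phi\circ\chi)-4\eps\big)\Li(x)-O(x^{11/12}\log x).
\]
This is the required lower bound. Applying it to $1-\Phi$, and subtracting from the count of all $\p\in\mathcal P$, gives the upper bound.
\end{proof}

\section{Two obstructions}

\subsection{Reducible characters}
As in the examples of \cite{Fi}, the obstruction is archimedean: a small prime cannot lie in a large residue class. The Chinese remainder theorem lets a character of small degree detect this for an exponentially large modulus.

\begin{proof}[Proof of Theorem \ref{reducible}]
Let $y$ be a large integer, let $M=200y^2$, and let $q$ be the product of the odd primes $r\le y$. Choose integers $b_r$ with $b_r(q/r)\equiv1\pmod r$. Then
\[
\frac aq\equiv\sum_r\Big\{\frac{ab_r}r\Big\}\pmod1
\]
for every integer $a$, where $\{\cdot\}$ denotes the fractional part.

Put $h(z)=\Re z+\Im z$. As $\psi$ runs over the characters modulo $r$, the functions $h\circ\psi=\frac{1-i}2\psi+\frac{1+i}2\bar\psi$ form an orthonormal basis of the real functions on $(\Z/r\Z)^\times$. So
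\[
M\{ab_r/r\}=\sum_\psi\beta_{r,\psi}\,h(\psi(a)),\qquad\beta_{r,\psi}\in(-M,M).
\]
Define a character of $\mathrm{Gal}(\Q(\zeta_q)/\Q)=(\Z/q\Z)^\times$ by
\[
\chi=\sum_r\sum_{\psi\bmod r}\big(\lceil\beta_{r,\psi}\rceil+M\big)\psi .
\]
All multiplicities lie between $1$ and $2M$. Hence $\chi$ is faithful and $d\le400y^4$. Also $d\ge M$, because $\beta_{r,1}>0$. Each constituent has conductor at most $y$, so $\Lo\le d(\log y+1)\le d\log d$.

The sum $M\sum_\psi\psi(a)$ is an integer multiple of $M$, and the rounding changes $h(\chi(a))$ by at most $2y^2$. Writing $\langle\cdot\rangle$ for the distance to the nearest integer, we obtain
\[
\Big\langle\frac{h(\chi(a))}M-\frac aq\Big\rangle\le\frac1{100}\qquad\text{for }(a,q)=1.
\]
Let $\Phi(z)=\min\big(1,\max(0,100\langle h(z)/M\rangle-2)\big)$, which is $1$-Lipschitz. Then $\Phi(\chi(p))=0$ for every prime $p\le q/100$ not dividing $q$, and $q/100\ge e^{y/2}\ge\exp(d^{1/4}/10)$.

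On the other hand, $\Phi(\chi(a))=1$ whenever $\langle a/q\rangle\ge1/25$. By M\"obius inversion, an interval of length $T$ contains $T\varphi(q)/q+O(2^{\pi(y)})$ integers prime to $q$, where $\varphi$ is Euler's function. So these $a$ form a proportion $23/25+o(1)$ of the reduced classes, which exceeds $9/10$ for large $y$.
\end{proof}

\subsection{Values of small density}

\begin{proposition}\label{barrier}
For each even $n\ge2$ there is a transitive group $G$ of degree $2n$ in which the set $D$ of elements with exactly $n$ fixed points has density $\delta\asymp n^{-3/2}$, and every real $f$ with $\E f>0$ and $f\le0$ outside $D$ satisfies $\|f\|\ge2^{n/2}\,\E f$. Moreover, $\varphi_G(D)\ge2^{n/2}\ge\exp(c_7\delta^{-2/3})$.
\end{proposition}

\begin{proof}
Take $G=C_2\wr C_n$, with base group $B=\mathbb F_2^n$. Elements outside $B$ have no fixed points. So $D$ consists of the $b\in B$ of Hamming weight $|b|=n/2$, and $\delta=\binom n{n/2}/(n2^n)$.

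We use the standard test of the weight modulo $4$. The function $1-\Re\,i^{|b|-n/2}$ is non-negative on $B$ and vanishes on $D$, so its product with $f$ is nowhere positive. Every Fourier coefficient of $i^{|b|}$ has modulus $2^{-n/2}$. Therefore
\[
0<\E f\le\E_Bf\le\big|\E_B\big(f(b)\,i^{|b|}\big)\big|\le2^{-n/2}\sum_{\xi\in\widehat B}\big|\langle f|_B,\xi\rangle\big| .
\]
The last sum equals $1$ for a linear character of a subgroup extended by zero, and it equals the degree for a character of $G$. It is thus at most $\|f\|$, and at most $\lambda(f)$ when $f$ is a class function.
\end{proof}

\end{document}
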